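\documentclass[11pt,letterpaper]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\sse}{\subseteq}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\emptyset}{\varnothing}

\title{An $\widetilde O(\sqrt{\log m})$-Approximation for\\ Precedence-Constrained Scheduling on Related Machines}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the scheduling of precedence-constrained jobs on $m$ related machines, to minimize makespan or weighted completion time. We give an $O(\sqrt{\log m}\,(\log\log m)^4)$-approximation algorithm for both objectives. The best previous ratio was $O(\log m/\log\log m)$. The algorithm rounds a semidefinite relaxation in which differences of completion times form a \emph{spreading metric}. This relaxation has integrality gap $\Omega(\sqrt{\log m})$, so the analysis is tight up to $\log\log m$ factors.
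\end{abstract}

\section{Introduction}\label{sec:intro}

Precedence constraints and heterogeneous machines are two basic features of scheduling problems. Either one alone allows a constant-factor approximation for makespan. Their combination is much less well understood, even when the machines are \emph{related}, that is, when they differ only in speed.

This paper is about that combination. We are given a partially ordered set of jobs and $m$ machines of different speeds, and we want a non-preemptive schedule of small makespan or weighted completion time. Chudak and Shmoys~\cite{CS99} gave an $O(\log m)$-approximation, and Li~\cite{Li17} improved it to $O(\log m/\log\log m)$. The approximability of the problem appears on the lists of ten open problems of both Schuurman and Woeginger~\cite{SW99} and Williamson and Shmoys~\cite{WS11}.

The algorithms of \cite{CS99,Li17} group the machines by speed, assign each job to a group, and run list scheduling. They lose a factor equal to the number of groups, since list scheduling may keep only one group busy at a time. The \emph{bags of tasks} studied by Gupta, Kumar and Singla~\cite{GKS21} show what goes wrong. Take $K$ bags in series, where each bag is suited to only one group and keeps it busy for one unit of time. Every group has load $1$, and every chain is short if the tasks are. Yet the makespan is $\Omega(K)$. So an algorithm that is compared only with loads and chains must lose the number of groups.

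To do better, we need a relaxation that knows when different groups can work concurrently. In \S\ref{sec:stmt} we write a semidefinite program for this purpose, and show that it has its own limit:

\begin{theorem}[Lower Bound]\label{thm:gap}
For infinitely many $m$, the relaxation of \S\ref{sec:stmt} has integrality gap $\Omega(\sqrt{\log m})$ for makespan.
\end{theorem}

Our main result is a rounding algorithm that almost reaches this limit. It gives the first ratio of the form $O(\log^{1-c} m)$ with $c>0$.

\begin{theorem}[Upper Bound]\label{thm:main}
There is a randomized $O(\sqrt{\log m}\,(\log\log m)^4)$-approximation algorithm, with expected polynomial running time, for makespan and for weighted completion time of precedence-constrained jobs on $m$ related machines. The jobs may have release dates.
\end{theorem}

The relaxation has a metric on the jobs, which stands for the difference between their completion times. A small ball contains little work, and comparable jobs are close whenever their fractional completion times are close. So if the fractional solution crowds a lot of work into a short interval, we can cut that work into mutually incomparable pieces. We run these pieces side by side with random delays.

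The difficulty is that crowding can recur at any number of time scales, so we cannot afford to lose even a constant factor per cut. We use three ideas.
\textbf{(i)}~We give each subproblem a time budget that is a \emph{concave} function of its load. Halving the time interval is then free. Every piece of a cut except the heaviest has time to spare, and this pays for its delay and for the congestion it causes. The heaviest piece pays nothing.
\textbf{(ii)}~There are only $O(\log m)$ machine groups, so a $1/\sqrt{\log m}$ fraction of the load can be scheduled naively. This lets us discard the boundaries of the cuts. It also confines the theorem of Arora, Rao and Vazirani~\cite{ARV09} to a base case, so that its loss is incurred only once.
\textbf{(iii)}~Jobs that have almost no work near them can be moved to slow machines. Hence the metric has only $\mathrm{poly}(m)$ relevant points, and the ratio does not depend on the number of jobs.

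\subsection{Related Work}

On identical machines, list scheduling is a $2$-approximation for makespan~\cite{Gra66}. This is optimal under a variant of the Unique Games Conjecture~\cite{Sve11}. On related machines, an $O(\sqrt m)$-approximation of Jaffe~\cite{Jaf80} preceded the results of \cite{CS99,Li17}, and Chekuri and Bender~\cite{CB01} gave a combinatorial $O(\log m)$-approximation. Bazzi and Norouzi-Fard~\cite{BN15} ruled out constant ratios under a hypothesis on $k$-partite graphs. Davies et al.~\cite{DKR22} derived polylogarithmic hardness from a conjecture on scheduling with fixed machine assignments; see \cite{GRT26} for recent hardness results in that model. In the non-clairvoyant setting, \cite{GKS21} gave a competitive ratio polynomial in the number of speeds for bags of tasks. Our algorithm is offline and handles arbitrary partial orders.

Several of our tools come from earlier work. We assign jobs to machines by filtering as in \cite{CS99}, and batch them by doubling as in \cite{HSSW97}. Our groups of doubling capacity resemble the increasing-capacity classes of \cite{GKS21}. Spreading metrics are due to \cite{ENRS00}, and they were combined with \cite{ARV09} for vertex ordering problems in \cite{CHKR10,FL07}. Davies et al.~\cite{DKR20} used metric clustering for scheduling with communication delays. From them we take the rule that a job stays in a cluster only if all its predecessors do. We also use region growing~\cite{LR99} and random delays~\cite{LMR94}; the latter were applied to tree-like precedences in \cite{KMPS09}. The new parts are the relaxation for related machines and the recursion that combines these tools with no loss per scale.

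\subsection{Paper Organization}

The relaxation is in \S\ref{sec:stmt}, and the algorithm is outlined in \S\ref{sec:alg}. In \S\ref{sec:tools} we give the basic operations and the idea of the proof. We treat sparse subproblems in \S\ref{sec:sparse} and general ones in \S\ref{sec:general}. The jobs are placed on actual machines in \S\ref{sec:machines}.

\section{Problem Statement and the $\Omega(\sqrt{\log m})$ Gap}\label{sec:stmt}

We have a set $J$ of jobs with a partial order $\prec$. Job $j$ has \emph{size} $p_j>0$, \emph{weight} $w_j\ge0$ and \emph{release date} $r_j\ge 0$. The machines have speeds $1=s_1\ge s_2\ge\dots\ge s_m>0$. Job $j$ runs without interruption on one machine $i$, for time $p_j/s_i$. It may start once it is released and all its predecessors have finished. Write $S_i:=s_1+\dots+s_i$, and from now on let $K:=\lfloor\log_2 m\rfloor+1$.

A metric $d$ is of \emph{negative type} if $d(x,x')=\|v_x-v_{x'}\|^2$ for some vectors $v_x$. We allow distinct points to be at distance zero. Let $B(x,R)$ be the closed ball of radius $R$ around $x$.

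The relaxation has assignment variables $y_{ij}\ge0$, completion times $C_j$, and a negative-type metric $d$ on $J$. We abbreviate
\[
P_j:=\sum_i y_{ij}\,\frac{p_j}{s_i},\qquad
y_j(k,R):=\sum_{i\,:\,S_i<2^{k+1},\ p_j/s_i\le R} y_{ij}.
\]
We minimize $\max_j C_j$ or $\sum_j w_jC_j$ subject to
\begin{alignat}{2}
\textstyle\sum_i y_{ij}=1,\qquad C_j&\ge r_j+P_j &\qquad&\forall j, \label{eq:assign}\\
C_{j'}-C_j&\ge \max\{P_{j'},\,d(j,j')\} &&\forall j\prec j', \label{eq:prec}\\
d(j,j')&\le C_j+C_{j'} &&\forall j,j', \label{eq:diam}\\
\sum_j p_j\Big(y_j(k,R)-\frac{d(x,j)}{4R}\Big)^{+}&\le 18R\cdot 2^k &&\forall x,k,R. \label{eq:spread}
\end{alignat}
In \eqref{eq:spread} we have $x\in J$ and $0\le k<K$, and $R$ ranges over the powers of two in $[\min_j p_j,\sum_j p_j]$. This is a semidefinite program of polynomial size. As is customary, we ignore the exponentially small error made in solving it.

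\begin{claim}\label{cl:valid}
Every schedule gives a feasible solution with the same completion times.
\end{claim}
\begin{proof}
Let $y$ be the assignment of the schedule, and let $d(j,j'):=|C_j-C_{j'}|$. This is a line metric, so it is of negative type. Only \eqref{eq:spread} needs an argument. Job $j$ contributes at most $p_j$ to its left side. It contributes only if it runs for time at most $R$, on a machine with $S_i<2^{k+1}$, and $|C_j-C_x|<4R$. All such jobs run inside $(C_x-5R,\,C_x+4R)$, on machines of total speed less than $2^{k+1}$.
\end{proof}

The instance for Theorem~\ref{thm:gap} has $h$ bags in series, as in \S\ref{sec:intro}, with speed classes like those of \cite{BN15}. Each job is labeled by a point of $\{0,1\}^{h^2}$, and it waits only for the jobs of the previous bag whose labels are within Hamming distance $2h$. These jobs look close in the metric. By concentration of measure, the bags must still run almost one after another. The details are in Appendix~\ref{app:gap}.

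\section{The Scheduling Algorithm}\label{sec:alg}

Fix a feasible solution $(y,C,d)$. By Claim~\ref{cl:valid}, the following statement implies Theorem~\ref{thm:main}.

\begin{theorem}[Rounding]\label{thm:round}
In expected polynomial time we can find a schedule in which every job $j$ finishes by time $O(\sqrt{\log m}\,(\log\log m)^4)\cdot C_j$.
\end{theorem}

The algorithm gives each job a \emph{type} and splits the jobs into \emph{batches}. For each batch it recursively builds a \emph{timetable}, which gives every job a time window but no machine. Finally it turns the timetables into a schedule.

\subsection{Types and Batches}

Let $i(j)$ be the smallest index with $\sum_{i\le i(j)}y_{ij}\ge1/2$. Define the \emph{type}, \emph{duration} and \emph{load} of $j$ to be
\[
k(j):=\lfloor\log_2 S_{i(j)}\rfloor,\qquad \ell_j:=p_j/s_{i(j)},\qquad \mu(j):=p_j/2^{k(j)}.
\]
There are at most $K$ types. At least half of $j$ is assigned to machines $i\ge i(j)$, so
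\[ \mu(j)\le p_j\le\ell_j\le 2P_j .\]
For a set $X$ of jobs, let $\mu(X)$ be its total load, and $\mu_k(X)$ the load of its type-$k$ jobs.

\begin{lemma}[Spreading]\label{lem:spread}
For all $x\in J$, all types $k$ and all $R>0$, we have $\mu_k(\{j\in B(x,R):\ell_j\le R\})\le144R$.
\end{lemma}
\begin{proof}
Let $R'\in[R,2R)$ be a power of two. If $R'<\min_jp_j$ then the set is empty. If $R'>\sum_jp_j$ then its load is less than $2R$. Otherwise we use \eqref{eq:spread} for $R'$. Each type-$k$ job of the set has $y_j(k,R')\ge\sum_{i\le i(j)}y_{ij}\ge1/2$, so it contributes at least $p_j/4$. The total size of these jobs is therefore at most $72R'\cdot2^k$.
\end{proof}

For an integer $h$, \emph{batch} $h$ consists of the jobs with $2^{h-1}<C_j\le2^h$. Until \S\ref{sec:together} we fix one batch $\mathcal B$, and rescale time so that $h=0$. Jobs of $\mathcal B$ then have duration at most $2$, and by \eqref{eq:diam} they are within distance $2$ of each other. Hence
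\begin{equation}\label{eq:load}
\mu_k(\mathcal B)\le288\qquad\text{for all }k.
\end{equation}

\subsection{Defining the Frames}

For $j\in\mathcal B$, let $I_j$ be a longest half-open dyadic interval inside $[C_j-P_j,C_j)\sse[0,1)$. Then $|I_j|\ge P_j/4\ge\ell_j/8$. By \eqref{eq:prec}, if $j\prec j'$ then $I_j$ lies entirely before $I_{j'}$.

A \emph{frame} is a pair $(X,D)$, where $D$ is a dyadic interval, $X\sse\mathcal B$, and $I_j\sse D$ for all $j\in X$. We always write $\delta$ for $|D|$.

\begin{claim}\label{cl:frame}
In a frame $(X,D)$:
\begin{enumerate}\itemsep0pt
\item[(a)] every chain has total duration at most $8\delta$;
\item[(b)] comparable jobs are at distance at most $5\delta$;
\item[(c)] $\mu_k(X\cap B(x,R))\le144R$ for all $x$, all $k$ and all $R\ge8\delta$.
\end{enumerate}
\end{claim}
\begin{proof}
The intervals $I_j$ along a chain are disjoint, which gives (a). Every $C_j$ lies between the left end of $D$ and the point $4\delta$ past its right end, so \eqref{eq:prec} gives (b). Part (c) follows from (a) and Lemma~\ref{lem:spread}.
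\end{proof}

\subsection{Defining the Timetables}

\begin{definition}[Timetable]
A \emph{timetable} of length $T$ for a set $X$ gives each $j\in X$ a half-open \emph{window} $W_j\sse[0,T)$ with $|W_j|\ge\ell_j$, such that $W_j$ lies entirely before $W_{j'}$ whenever $j\prec j'$. Job $j$ is \emph{lazy} if $|W_j|\ge m^2\mu(j)$. The \emph{congestion} $u_k(t)$ is the sum of $\mu(j)/|W_j|$ over the non-lazy type-$k$ jobs with $t\in W_j$.
\end{definition}

A lazy job has enough time to run on a very slow machine, so we leave it out of the congestion. Note that $\int u_k\,dt\le\mu_k(X)$. We measure high congestion using $\varphi(u):=e^u-1-u$, which is increasing and is at most $u^2$ on $[0,1]$.

\begin{definition}[Smoothness]
The \emph{penalty} of type $k$ is $\Phi_k:=\int\varphi(u_k(t))\,dt$. A random timetable for $X$ is \emph{$\eta$-smooth} if $\E[\Phi_k]\le\eta\cdot\mu_k(X)$ for every $k$.
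\end{definition}

The length of a random timetable will always be deterministic. The recursion first fixes all its sets, and the expectation is over random delays chosen afterwards.

Let $A$ be a large absolute constant, and define
\[
\Lambda:=\ln K,\qquad \rho:=A\Lambda\sqrt K,\qquad G:=2000\Lambda\rho,\qquad
\Psi(M):=G\Big(1+\ln(1+M)+\frac MK\Big).
\]
If $m$ is bounded by a constant, then by \eqref{eq:load} machine $1$ alone finishes $\mathcal B$ in time $O(1)$. So we assume that $m$ is large. In particular $1+2K\rho\le K^2$.

Call a frame \emph{legal} if $\mu_k(X)\le2\rho\delta$ for all $k$. Its \emph{density} is $M:=\mu(X)/\delta$. For a legal frame,
\begin{equation}\label{eq:psi}
M\le K^2\qquad\text{and}\qquad G\le\Psi(M)\le G(3\Lambda+M/K).
\end{equation}
The core of the paper is the following statement.

\begin{theorem}[Smooth Timetables]\label{thm:table}
Every legal frame of density $M$ has a $1$-smooth timetable of length $\delta\,\Psi(M)$. It can be sampled in expected polynomial time.
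\end{theorem}

\section{The Analysis and Intuition}\label{sec:tools}

\subsection{Building and Combining Timetables}

Suppose no job of $X_2$ precedes a job of $X_1$. Then we may \emph{concatenate} timetables for $X_1$ and $X_2$. Lengths and penalties add, so $\eta$-smoothness is preserved.

We may also \emph{stretch} a timetable by a factor $s\ge1$. Lazy jobs stay lazy, so the new congestion at time $t$ is at most $u_k(t/s)/s$. Since $\varphi(u/s)\le\varphi(u)/s^2$, an $\eta$-smooth timetable becomes $(\eta/s)$-smooth.

The next lemma is the naive method, which does not try to overlap different types.

\begin{lemma}[List Scheduling]\label{lem:list}
Let $(X,D)$ be a frame, and let $Z\sse X$ be a set, possibly empty, in which every chain has load at most $\delta/m^2$. Then $X$ has a $\frac14$-smooth timetable of length $72\delta+8\mu(X\setminus Z)$.
\end{lemma}
\begin{proof}
A job $j\in Z$ gets a window of length $\max\{\ell_j,m^2\mu(j)\}$, which starts as soon as its predecessors finish. It is lazy. Any other job gets a window of length $\ell_j$, and has \emph{rate} $\mu(j)/\ell_j\le1$. We start an available such job whenever the total rate of the running jobs outside $Z$ is at most $1$. This total never exceeds $2$.

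Take the job that finishes last, then its predecessor that finishes last, and so on. At every time, either a job of this chain is running or the total rate exceeds $1$. Times of the first kind add up to at most $8\delta+\delta$, and times of the second kind to at most $\mu(X\setminus Z)$. Now stretch by $8$. Then $u_k\le1/4$, so $\varphi(u_k)\le u_k/4$.
\end{proof}

The last operation runs incomparable sets side by side. The important feature is that one set $X_0$ is not delayed, and is not charged for any of the extra penalty.

\begin{lemma}[Merging]\label{lem:merge}
Let $X$ be the disjoint union of $X_0,X_1,X_2,\dots$, where jobs in different parts are incomparable. Suppose $X_0$ has a $1$-smooth timetable of length $T_0$, and each other part has an $\eta$-smooth timetable of length $T_1$, where $\eta\le1$. Let $\Delta\ge2\max_k\mu_k(X)$. Then $X$ has a timetable of length $\max\{T_0,T_1+\Delta\}$ with
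\[
\E[\Phi_k]\le\mu_k(X_0)+\Big(\eta+\frac{8\mu_k(X)}{\Delta}\Big)\,\mu_k(X\setminus X_0)\qquad\text{for all }k.
\]
\end{lemma}
\begin{proof}
Sample the timetables independently. Delay each $X_i$ with $i\ge1$ by an independent uniform amount in $[0,\Delta]$, and superimpose all the timetables.

Fix $k$. Let $u^i$ be the type-$k$ congestion of $X_i$ after its delay, let $\Phi^i$ be its penalty, and put $g_i(t):=\E[e^{u^i(t)}-1]$. Then
\[
\textstyle\int g_i=\E[\Phi^i]+\E\int u^i\le2\mu_k(X_i).
\]
For $i\ge1$ the uniform delay gives $g_i(t)\le2\mu_k(X_i)/\Delta$ for all $t$. Hence $\sum_{i\ge1}g_i(t)\le\gamma$, where $\gamma:=2\mu_k(X\setminus X_0)/\Delta\le1$. By independence,
\[
\E[e^{u_k(t)}-1]=\prod_{i\ge0}(1+g_i)-1=\sum_{i\ge0}g_i\prod_{i'>i}(1+g_{i'})\le e^\gamma\sum_{i\ge0}g_i\le(1+2\gamma)\sum_{i\ge0}g_i.
\]
Integrate over $t$ and subtract $\E\int u_k=\sum_i\E\int u^i$. This gives $\E[\Phi_k]\le\sum_i\E[\Phi^i]+4\gamma\,\mu_k(X)$, which implies the claim.
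\end{proof}

\subsection{Cutting a Frame}

Let $(Y,D)$ be a frame, let $f$ be a $1$-Lipschitz function on the jobs, and let $a$ be a threshold. Define
\begin{align*}
Y^-&:=\{j\in Y: f(j')\le a\text{ for all }j'\in Y\text{ with }j'\preceq j\},\\
Y^+&:=\{j\in Y: f(j')>a\text{ for all }j'\in Y\text{ with }j'\preceq j\}.
\end{align*}
These are the two \emph{sides} of the \emph{cut}, and $Y^0:=Y\setminus(Y^-\cup Y^+)$ is its \emph{boundary}. By Claim~\ref{cl:frame}(b),
\begin{equation}\label{eq:cut}
\{j\in Y:f(j)\le a-5\delta\}\sse Y^-\qquad\text{and}\qquad Y^0\sse\{j:a-5\delta<f(j)\le a+5\delta\}.
\end{equation}

Both sides are down-closed in $Y$. If we go on cutting sides, we obtain disjoint down-closed \emph{pieces} of $Y$. Jobs in different pieces are incomparable, and no boundary job precedes a job in a piece. So \emph{we may merge timetables for the pieces, and then append a timetable for the union of the boundaries.}

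\subsection{The High-Level Proof Idea}

To prove Theorem~\ref{thm:table} we would like to halve $D$ and recurse. This is free because $\Psi$ is concave. It fails only when some type has load above $\rho\delta$, since then a half may be illegal. In that case Claim~\ref{cl:frame}(c) says that no ball of radius $\rho\delta/288$ holds more than half of this load. We cut the frame into such balls, a sparse remainder, and a boundary.

The terms of $\Psi$ pay for the three costs of this step. The constant term $G$ pays for the sparse remainder. The logarithmic term leaves $\Omega(G\delta)$ spare time to each ball other than the heaviest, because its density is at most $M/2$. We spend part of this on a random delay. We spend the rest on stretching the ball's timetable, which cancels the extra penalty from merging. Finally, the linear term frees $G/K$ units of time for each unit of load outside the heaviest ball. Region growing makes the boundary an $O(1/\sqrt K)$ fraction of that load, so it can be list scheduled as long as $G\gg\sqrt K$.

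\section{Analysis I: Sparse Frames}\label{sec:sparse}

Let $R_0:=\rho\delta/576$. A frame $(Y,D)$ is \emph{sparse} if $\mu(Y\cap B(x,R_0))<\delta$ for every $x\in Y$. This section is the only place where we use that $d$ is of negative type.

\begin{theorem}[{Arora, Rao and Vazirani~\cite[Theorem 1]{ARV09}}]\label{thm:arv}
For every $c>0$ there is $c'>0$ with the following property. Let $v_1,\dots,v_n$ be unit vectors whose squared distances obey the triangle inequality, with $\sum_{a<b}\|v_a-v_b\|^2\ge cn^2$. Then a randomized polynomial-time algorithm finds two sets of at least $c'n$ indices each, such that $\|v_a-v_b\|^2\ge c'/\sqrt{\log n}$ for all $a$ in one set and $b$ in the other.
\end{theorem}

The output can be checked, so we repeat the algorithm until it succeeds. We use the following weighted form, which is derived in Appendix~\ref{app:arv}.

\begin{corollary}\label{cor:arv}
There is an absolute constant $c_0\in(0,1)$ with the following property. Let $\pi$ be a probability measure on an $n$-point metric of negative type, such that every ball of radius $R$ has measure at most $1/4$. Then in expected polynomial time we can find sets $V_1,V_2$ with $\pi(V_1),\pi(V_2)\ge c_0$ and $d(V_1,V_2)\ge c_0R/\sqrt{\log n}$.
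\end{corollary}

\begin{lemma}[Sparse Frames]\label{lem:sparse}
Every legal sparse frame $(Y,D)$ has a $\frac12$-smooth timetable of length $G\delta$.
\end{lemma}
\begin{proof}
We first reduce the number of relevant points. Start with $Z:=Y$. While some $x\in Y$ has $\mu(Z\cap B(x,5\delta))\ge\delta/m^2$, make $x$ a \emph{center}, assign the jobs of $Z\cap B(x,5\delta)$ to it, and remove them from $Z$. By \eqref{eq:psi} there are at most $K^2m^2\le m^4$ centers. A chain in the final set $Z$ lies within distance $5\delta$ of any of its members, so its load is less than $\delta/m^2$. Thus $Z$ satisfies the hypothesis of Lemma~\ref{lem:list}. For $U\sse Y$ define $\nu(U):=\mu(U\setminus Z)$, and call $U$ \emph{small} if $\nu(U)<4\delta$.

\begin{claim}\label{cl:split}
There is an absolute constant $c_1$ such that every $U\sse Y$ that is not small has a cut with
\[
\nu(U^-),\,\nu(U^+)\le(1-c_0)\,\nu(U)\qquad\text{and}\qquad\nu(U^0)\le\frac{c_1}{A\Lambda}\,\nu(U).
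\]
\end{claim}
\begin{proof}
For a center $x$, let $\pi(x)$ be the load of the jobs of $U$ assigned to $x$, divided by $\nu(U)$. Since $Y$ is sparse, the centers within distance $R_0-5\delta\ge R_0/2$ of any one center have measure at most $\delta/\nu(U)\le1/4$. Corollary~\ref{cor:arv} gives sets $V_1,V_2$ of centers at distance
\[ L\ge \frac{c_0R_0}{2\sqrt{\log m^4}}=\Omega(A\Lambda\delta).\]
Let $f:=d(\cdot,V_1)$, and consider the thresholds $10\delta,20\delta,\dots$ below $L-5\delta$. There are $\Omega(A\Lambda)$ of them. By \eqref{eq:cut} their boundaries are disjoint, so one of the boundaries is as light as claimed. Jobs assigned to $V_1$ have $f\le5\delta$, so they are not in $U^+$. Jobs assigned to $V_2$ have $f\ge L-5\delta$, so they are not in $U^-$. Hence each side misses a $c_0$ fraction of $\nu(U)$.
\end{proof}

We schedule $Y$ in \emph{rounds}, starting with $U:=Y$. In one round we apply Claim~\ref{cl:split} to $U$, and recursively to both sides, until all pieces are small. Since $\nu(U)\le K^2\delta$, there are at most $2\Lambda/c_0$ levels of cuts. The sets cut at one level are disjoint. So the union $U'$ of all the boundaries satisfies
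\[
\nu(U')\le\frac{2\Lambda}{c_0}\cdot\frac{c_1}{A\Lambda}\,\nu(U)\le\frac{\nu(U)}2,
\]
provided $A\ge4c_1/c_0$. The next round works on $U'$. A small set is a single piece with no boundary, so there are at most $\log_2K^2+1\le4\Lambda$ rounds.

By Lemma~\ref{lem:list}, each small piece has a $\frac14$-smooth timetable of length $104\delta$. Merge the pieces of a round by Lemma~\ref{lem:merge}, with $X_0=\emptyset$ and $\Delta=64\rho\delta$. The frame is legal, so $8\mu_k(U)/\Delta\le1/4$. The result is $\frac12$-smooth and has length at most $65\rho\delta$. Concatenating the rounds gives length at most $260\Lambda\rho\delta\le G\delta$.
\end{proof}

\section{Analysis II: General Frames}\label{sec:general}

We now prove Theorem~\ref{thm:table}. Call a legal frame \emph{calm} if $\mu_k(X)\le\rho\delta$ for all $k$, and \emph{crowded} otherwise. We reduce a calm frame to legal frames of half the length, and a crowded frame to calm frames of the same length. The recursion stops at empty frames, for which there is nothing to prove.

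\subsection{Handling Calm Frames}

Let $X_L$ and $X_R$ be the jobs of $X$ whose intervals $I_j$ lie in the left and right halves of $D$. They form legal frames of length $\delta/2$, so by induction they have $1$-smooth timetables. No job of $X_R$ precedes a job of $X_L$. Concatenating gives a $1$-smooth timetable for $X_0:=X_L\cup X_R$. Since $\Psi$ is concave and increasing, its length is
\[
\frac\delta2\,\Psi\Big(\frac{2\mu(X_L)}\delta\Big)+\frac\delta2\,\Psi\Big(\frac{2\mu(X_R)}\delta\Big)\le\delta\,\Psi(M).
\]

The remaining jobs form a set $X_1$ and have $I_j=D$. Each of them is incomparable with every other job of $X$. Give them all the window $[0,2\rho\delta)$, which is long enough by Claim~\ref{cl:frame}(a). The congestion is at most $1/2$, so this timetable is $\frac12$-smooth. Now apply Lemma~\ref{lem:merge} with $\Delta=16\rho\delta$. Since $8\mu_k(X)/\Delta\le1/2$, the result is $1$-smooth. Its length is at most $\max\{\delta\Psi(M),18\rho\delta\}=\delta\Psi(M)$.

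\subsection{Decomposing Crowded Frames}

\begin{lemma}[Decomposition]\label{lem:decomp}
By repeated cuts, a crowded frame $(X,D)$ can be partitioned into pieces $H_0,H_1,\dots$ and $Y$, and a union of boundaries $N$, with the following properties.
\begin{enumerate}\itemsep0pt
\item[(a)] Each $(H_i,D)$ is calm, and $H_0$ has the largest load among the $H_i$. (Possibly $H_0=\emptyset$.)
\item[(b)] The frame $(Y,D)$ is sparse.
\item[(c)] The load $\xi:=\mu(X)-\mu(H_0)$ satisfies $\xi\ge\rho\delta/2$ and $\mu(N)\le2\xi/\sqrt K$.
\end{enumerate}
\end{lemma}
\begin{proof}
By Claim~\ref{cl:frame}(c), a ball of radius $2R_0$ contains at most $288R_0=\rho\delta/2$ load of each type in $X$. Some type has load more than $\rho\delta$ in $X$. So at least $\rho\delta/2$ load lies outside any such ball.

Start with $Y:=X$. While $Y$ is not sparse, pick $x\in Y$ with $\mu(Y\cap B(x,R_0))\ge\delta$ and cut off a ball around it, as follows. Let $\eps:=1/\sqrt K$ and $Q:=\lfloor R_0/(10\delta)\rfloor$. If $A$ is large enough then $Q\ge8\Lambda\sqrt K$. For $0\le q\le Q$ define
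\[
R_q:=R_0+10\delta q\le2R_0,\qquad\beta_q:=\mu(Y\cap B(x,R_q)),\qquad z_q:=\frac{\beta_q}{\mu(X)-\beta_q}.
\]
Both $\beta_q$ and $\mu(X)-\beta_q$ lie in $[\delta,K^2\delta]$, so $z_Q/z_0\le K^4\le(1+\eps)^Q$. Hence there is some $q<Q$ with
\[
\frac{z_{q+1}}{z_q}=\frac{\beta_{q+1}}{\beta_q}\cdot\frac{\mu(X)-\beta_q}{\mu(X)-\beta_{q+1}}\le1+\eps .
\]
Both factors are at least $1$, so both are at most $1+\eps$. In other words,
\[ \beta_{q+1}-\beta_q\le\eps\cdot\min\{\beta_q,\ \mu(X)-\beta_{q+1}\}.\]
Cut $Y$ using $f=d(x,\cdot)$ and the threshold $R_q+5\delta$. Output the piece $H:=Y^-$, add $Y^0$ to $N$, and continue with $Y:=Y^+$. By \eqref{eq:cut} we have $\beta_q\le\mu(H)\le\beta_{q+1}$ and $\mu(Y^0)\le\beta_{q+1}-\beta_q$. Therefore
\begin{equation}\label{eq:shell}
\mu(Y^0)\le\eps\cdot\min\{\mu(H),\ \mu(X)-\mu(H)\}.
\end{equation}

Each piece $H$ is nonempty, so the process ends, and then (b) holds. Name the heaviest piece $H_0$, or let $H_0:=\emptyset$ if no cut was made. Every piece lies in a ball of radius $2R_0$, which gives (a) and $\xi\ge\rho\delta/2$. Finally, use the second bound in \eqref{eq:shell} for $H_0$ and the first bound for the other pieces. This gives $\mu(N)\le\eps\xi+\eps\sum_{i\ge1}\mu(H_i)\le2\eps\xi$.
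\end{proof}

\subsection{Handling Crowded Frames}

Apply Lemma~\ref{lem:decomp}. We build timetables for the parts, merge those of the pieces, and append that of $N$.

\medskip\noindent\textbf{The boundary.}
Lemma~\ref{lem:list} with $Z=\emptyset$ gives a $\frac14$-smooth timetable for $N$. By Lemma~\ref{lem:decomp}(c), its length is
\begin{equation}\label{eq:TN}
T_N:=72\delta+8\mu(N)\le\Big(\frac{144}\rho+\frac{16}{\sqrt K}\Big)\xi\le\frac{G\xi}{4K}\le\frac{G\delta M}{4K}.
\end{equation}

\medskip\noindent\textbf{The heaviest piece.}
By induction $H_0$ has a $1$-smooth timetable. Its density is $M-\xi/\delta$, so by the linear term of $\Psi$ its length is
\[
T_0:=\delta\,\Psi(M-\xi/\delta)\le\delta\,\Psi(M)-G\xi/K\le\delta\,\Psi(M)-T_N .
\]

\medskip\noindent\textbf{The other pieces.}
For $i\ge1$ the density of $H_i$ is at most $M/2$. By induction it has a $1$-smooth timetable of length $\delta\Psi(M/2)$. So does $Y$, by Lemma~\ref{lem:sparse} and because $\Psi\ge G$. Stretch all these timetables by $1+\theta$, where $\theta:=1/(12\Lambda)$. They become $\eta$-smooth with $\eta:=1-\theta/2\ge1/(1+\theta)$, and their length is $T_1:=(1+\theta)\,\delta\Psi(M/2)$.

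Since $M>\rho\ge4$, we have $\ln\frac{1+M}{1+M/2}\ge\frac12$. Together with \eqref{eq:psi}, this gives
\[
\Psi(M/2)\le\Psi(M)-\frac G2-\frac{GM}{2K}\qquad\text{and}\qquad\theta\,\Psi(M/2)\le\frac G4+\frac{GM}{4K}.
\]
Set $\Delta:=G\delta/4$. Adding the two inequalities and using \eqref{eq:TN},
\[
T_1+\Delta\le\delta\,\Psi(M)-\frac{G\delta M}{4K}\le\delta\,\Psi(M)-T_N.
\]

\medskip\noindent\textbf{Merging.}
Apply Lemma~\ref{lem:merge} to the pieces, with $X_0=H_0$. The frame is legal, so
\[
\frac{8\mu_k(X)}\Delta\le\frac{64\rho}G=\frac{64}{2000\Lambda}\le\frac\theta2=1-\eta .
\]
Hence the merged timetable is $1$-smooth, and its length is at most $\delta\Psi(M)-T_N$. Appending the timetable for $N$ gives a $1$-smooth timetable for $X$ of length $\delta\Psi(M)$.

\medskip
It remains to bound the running time. The length of the frame halves at least once in every two levels of the recursion, and a frame is empty once $\delta<\min_j|I_j|$. So the depth is polynomial in the input length. The frames at any one level have disjoint job sets, and each takes expected polynomial time. This completes the proof of Theorem~\ref{thm:table}.\qed

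\section{Analysis III: From Timetables to Schedules}\label{sec:machines}

By \eqref{eq:load}, the frame $(\mathcal B,[0,1))$ is legal and has density at most $288K$. Theorem~\ref{thm:table} gives a timetable of length $O(G\Lambda)$, whose congestions $u_k$ satisfy $\sum_k\E[\Phi_k]\le288K$. Stretch it by $\lambda:=1200\Lambda$. From now on, windows and laziness refer to the stretched timetable, which has length $O(G\Lambda^2)$.

The congestion of every type at time $t$ is at most $v(t):=\max_ku_k(t/\lambda)/\lambda$. Call $t$ \emph{hot} if $v(t)>1/400$, which means that some $u_k(t/\lambda)$ exceeds $3\Lambda$. For large $K$ we have $\varphi(u)\ge K^2u$ whenever $u\ge3\Lambda$. Therefore
\begin{equation}\label{eq:hot}
\int v\,dt\le288K\qquad\text{and}\qquad\E\int_{\text{hot}}v\,dt\le\frac{\sum_k\E[\Phi_k]}{K^2}\le\frac{288}K .
\end{equation}

We will follow the timetable with a clock that stops whenever a job cannot find a machine, and show that the clock rarely stops.

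\subsection{Defining the Blocks}

Let $b:=2\lceil2\log_2K\rceil$. For each $c\ge1$ with $2^{c+1}b\le m$, \emph{block} $c$ consists of the machines $2^cb+1,\dots,2^{c+1}b$. There are at most $K$ blocks. Let $\sigma_c$ be the slowest speed in block $c$. Split the block into $n_c:=2^{c-1}b$ \emph{regular} machines and $n_c$ \emph{reserve} machines. The $4n_c$ machines that follow block $c$ have speed at most $\sigma_c$. Hence, for every machine $i$,
\begin{equation}\label{eq:cap}
\sum_{c\,:\,2^{c+1}b<i}n_c\sigma_c\ \ge\ \frac{S_i-4b}4 .
\end{equation}

Each job $j$ gets a set of \emph{admissible} machines and a \emph{slot} $W'_j\sse W_j$, such that it takes time at most $|W'_j|$ on any admissible machine. There are three kinds of jobs.

\medskip\noindent\emph{Jobs of low type,} meaning $2^{k(j)}<8b$. Only machine $1$ is admissible, and $W'_j:=W_j$. The job fits because $p_j\le\ell_j$.

\medskip\noindent\emph{Other lazy jobs.} The reserve machines of all blocks with $\sigma_c\ge1/m$ are admissible, and $W'_j:=W_j$. The job takes time at most $mp_j\le m^2\mu(j)\le|W_j|$. If there is such a job then $S_m\ge8b\ge16$. Blocks with $\sigma_c<1/m$ contribute less than $1$ to the sum in \eqref{eq:cap}. So the admissible machines have total speed at least $S_m/8-1\ge S_m/16$.

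\medskip\noindent\emph{Regular jobs,} meaning all the rest. Lay out consecutive segments of lengths $n_1\sigma_1,n_2\sigma_2,\dots$ on the real line, starting at $0$. A job $j$ of type $k$ picks a uniform point of $[2^{k-4},2^{k-3})$, and joins the block $c$ whose segment contains this point. Since $S_{i(j)}\ge2^k\ge8b$, inequality \eqref{eq:cap} shows that this block exists and that $\sigma_c\ge s_{i(j)}$. The regular machines of block $c$ are admissible for $j$. The slot $W'_j$ has length $p_j/\sigma_c\le\ell_j\le|W_j|/2$, and starts at a uniform point in the first half of $W_j$. All these choices are independent.

\medskip
Let $\pi_{kc}$ be the probability that a regular type-$k$ job joins block $c$. The ranges $[2^{k-4},2^{k-3})$ are disjoint, so
\begin{equation}\label{eq:share}
\textstyle\sum_k\pi_{kc}\,2^k\le16\,n_c\sigma_c .
\end{equation}

\subsection{Running the Clock}

The clock advances at unit speed. When it reaches the start of a slot $W'_j$, we start $j$ on an idle admissible machine. If there is none, the clock \emph{stalls} until there is one. Running jobs continue during a stall.

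The clock never runs faster than real time, so job $j$ has finished when the clock reaches the end of $W'_j$. Thus all precedence constraints hold. The makespan is at most the length of the timetable plus the total stall time.

\begin{lemma}[Stalls]\label{lem:stall}
The expected total stall time is $O(\Lambda)$.
\end{lemma}
\begin{proof}
During a stall for a job of low type, machine $1$ is busy. By \eqref{eq:load}, these jobs have total size at most $288\cdot16b=O(\Lambda)$. During a stall for another lazy job, machines of total speed at least $S_m/16$ are busy. The whole batch has size at most $576S_m$, so these stalls last $O(1)$ in total.

Now fix the timetable and a block $c$. Let $F_c(t)$ be the number of regular jobs of block $c$ whose slots contain $t$. It is a sum of independent indicators. Using $p_j=2^{k(j)}\mu(j)$ and \eqref{eq:share}, its mean is at most
\[
e_c(t):=\sum_{j\text{ regular}\,:\ t\in W_j}\pi_{k(j)c}\cdot\frac{2}{|W_j|}\cdot\frac{p_j}{\sigma_c}\ \le\ 32\,n_c\,v(t).
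\]
If $t$ is not hot then $e_c(t)\le n_c/12$. The Chernoff bound $\Pr[F\ge x]\le2^{-x}$ for $x\ge6\,\E[F]$ then gives
\[ \Pr[F_c(t)\ge n_c/2]\le2^{-b/2}\le K^{-2}.\]

Call a regular job of block $c$ \emph{unlucky} if the start of its slot lies in the slots of at least $n_c/2$ other regular jobs of the block. Any point lies in the slots of at most $n_c/2$ jobs of the block that are not unlucky; to see this, consider the one among them that starts last. During a stall for block $c$, all $n_c$ regular machines run jobs whose slots contain the current clock time. So at least $n_c/2$ of them run unlucky jobs. The stall time for block $c$ is therefore at most $2/n_c$ times the total slot length of its unlucky jobs.

Given that $j$ joins block $c$ and its slot starts at $t$, it is unlucky with probability at most $\Pr[F_c(t)\ge n_c/2]$. The start has probability density at most $2/|W_j|$ on $W_j$. So the expected stall time for block $c$ is at most
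\[
\frac2{n_c}\int e_c(t)\,\Pr[F_c(t)\ge n_c/2]\,dt\ \le\ 64\Big(K^{-2}\int v\,dt+\int_{\text{hot}}v\,dt\Big).
\]
By \eqref{eq:hot}, the expectation of this over the timetable is $O(1/K)$. Summing over the blocks gives $O(1)$.
\end{proof}

\subsection{Putting it Together}\label{sec:together}

\begin{proof}[Proof of Theorem~\ref{thm:round}]
By Lemma~\ref{lem:stall}, the schedule for $\mathcal B$ has expected makespan $O(G\Lambda^2)=O(\sqrt K\,\Lambda^4)$. Let $\Gamma\ge1$ be twice this bound. We repeat the construction until the makespan is at most $\Gamma$, which takes at most two attempts in expectation.

Undoing the rescaling, batch $h$ has a schedule of length $\Gamma2^h$. Run it during $[\Gamma2^h,\Gamma2^{h+1}]$. By \eqref{eq:prec}, no job precedes a job of an earlier batch. A job $j$ of batch $h$ has $r_j\le C_j\le2^h$, so it starts after its release date. It finishes by time $\Gamma2^{h+1}\le4\Gamma C_j$. Finally, $\Gamma=O(\sqrt{\log m}\,(\log\log m)^4)$.
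\end{proof}

\section{Discussion}

We have not optimized the constants or the power of $\log\log m$, and the improvement over \cite{Li17} is asymptotic. We leave four questions. (i)~Is the integrality gap exactly $\Theta(\sqrt{\log m})$? (ii)~Theorem~\ref{thm:gap} limits only our relaxation. Is there a matching hardness result, or does a stronger relaxation do better? (iii)~Is there a fast combinatorial algorithm with a similar ratio, as \cite{CB01} is for \cite{CS99}? (iv)~Does the concave budget of \S\ref{sec:general} help with communication delays or with unrelated machines?

{\small
\begin{thebibliography}{HSSW97}

\bibitem[ARV09]{ARV09}
S.~Arora, S.~Rao, and U.~Vazirani.
Expander flows, geometric embeddings and graph partitioning.
\emph{J. ACM}, 56(2), Article 5, 2009.

\bibitem[BN15]{BN15}
A.~Bazzi and A.~Norouzi-Fard.
Towards tight lower bounds for scheduling problems.
In \emph{Proceedings of ESA}, pages 118--129, 2015.

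\bibitem[CB01]{CB01}
C.~Chekuri and M.~A. Bender.
An efficient approximation algorithm for minimizing makespan on uniformly related machines.
\emph{J. Algorithms}, 41(2):212--224, 2001.

\bibitem[CHKR10]{CHKR10}
M.~Charikar, M.~T. Hajiaghayi, H.~Karloff, and S.~Rao.
$\ell_2^2$ spreading metrics for vertex ordering problems.
\emph{Algorithmica}, 56(4):577--604, 2010.

\bibitem[CS99]{CS99}
F.~A. Chudak and D.~B. Shmoys.
Approximation algorithms for precedence-constrained scheduling problems on parallel machines that run at different speeds.
\emph{J. Algorithms}, 30(2):323--343, 1999.

\bibitem[DKR$^+$20]{DKR20}
S.~Davies, J.~Kulkarni, T.~Rothvoss, J.~Tarnawski, and Y.~Zhang.
Scheduling with communication delays via LP hierarchies and clustering.
In \emph{Proceedings of FOCS}, 2020.

\bibitem[DKR$^+$22]{DKR22}
S.~Davies, J.~Kulkarni, T.~Rothvoss, S.~Sandeep, J.~Tarnawski, and Y.~Zhang.
On the hardness of scheduling with non-uniform communication delays.
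In \emph{Proceedings of SODA}, 2022.

\bibitem[ENRS00]{ENRS00}
G.~Even, J.~Naor, S.~Rao, and B.~Schieber.
Divide-and-conquer approximation algorithms via spreading metrics.
\emph{J. ACM}, 47(4):585--616, 2000.

\bibitem[FL07]{FL07}
U.~Feige and J.~R. Lee.
An improved approximation ratio for the minimum linear arrangement problem.
\emph{Inf. Process. Lett.}, 101(1):26--29, 2007.

\bibitem[GKS21]{GKS21}
A.~Gupta, A.~Kumar, and S.~Singla.
Bag-of-tasks scheduling on related machines.
arXiv:2107.06216, 2021.

\bibitem[Gra66]{Gra66}
R.~L. Graham.
Bounds for certain multiprocessing anomalies.
\emph{Bell System Tech. J.}, 45(9):1563--1581, 1966.

\bibitem[GRT26]{GRT26}
V.~Guruswami, X.~Ren, and S.~Tang.
Inapproximability of unique-machine precedence scheduling for unit-length jobs.
arXiv:2607.26590, 2026.

\bibitem[HSSW97]{HSSW97}
L.~A. Hall, A.~S. Schulz, D.~B. Shmoys, and J.~Wein.
Scheduling to minimize average completion time: off-line and on-line approximation algorithms.
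\emph{Math. Oper. Res.}, 22(3):513--544, 1997.

\bibitem[Jaf80]{Jaf80}
J.~M. Jaffe.
Efficient scheduling of tasks without full use of processor resources.
\emph{Theoret. Comput. Sci.}, 12(1):1--17, 1980.

\bibitem[KMPS09]{KMPS09}
V.~S.~A. Kumar, M.~V. Marathe, S.~Parthasarathy, and A.~Srinivasan.
Scheduling on unrelated machines under tree-like precedence constraints.
\emph{Algorithmica}, 55(1):205--226, 2009.

\bibitem[Li17]{Li17}
S.~Li.
Scheduling to minimize total weighted completion time via time-indexed linear programming relaxations.
In \emph{Proceedings of FOCS}, pages 283--294, 2017.

\bibitem[LMR94]{LMR94}
F.~T. Leighton, B.~M. Maggs, and S.~B. Rao.
Packet routing and job-shop scheduling in $O(\text{congestion}+\text{dilation})$ steps.
\emph{Combinatorica}, 14(2):167--186, 1994.

\bibitem[LR99]{LR99}
F.~T. Leighton and S.~Rao.
Multicommodity max-flow min-cut theorems and their use in designing approximation algorithms.
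\emph{J. ACM}, 46(6):787--832, 1999.

\bibitem[Sve11]{Sve11}
O.~Svensson.
Hardness of precedence constrained scheduling on identical machines.
\emph{SIAM J. Comput.}, 40(5):1258--1274, 2011.

\bibitem[SW99]{SW99}
P.~Schuurman and G.~J. Woeginger.
Polynomial time approximation algorithms for machine scheduling: ten open problems.
\emph{J. Sched.}, 2(5):203--213, 1999.

\bibitem[WS11]{WS11}
D.~P. Williamson and D.~B. Shmoys.
\emph{The Design of Approximation Algorithms}.
Cambridge University Press, 2011.

\end{thebibliography}
}

\appendix

\section{Missing Proofs of Section~\ref{sec:stmt}}\label{app:gap}

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
Let $h\ge8$ be an integer, and put $n:=h^2$ and $\kappa:=2h^2$. For $a=1,\dots,h$, \emph{class} $a$ has $m_a:=2^n\kappa^{2(a-1)}$ machines of speed $\kappa^{-(a-1)}$. Thus $\log m=O(h^2)$. \emph{Bag} $a$ has $hm_a$ jobs, each of which takes time $1/h$ on class $a$. The jobs of a bag are labeled by points of $\{0,1\}^n$, with all labels equally frequent. A job of bag $a$ precedes a job of bag $a+1$ if their labels are within Hamming distance $2h$, and $\prec$ is the transitive closure of this relation. All release dates are $0$.

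\medskip\noindent\textbf{The relaxation has value at most $5$.}
Assign each job $j$ of bag $a$ uniformly to class $a$, and set $C_j:=1+4a/h$. Let $d$ be $2/n$ times the Hamming distance between labels. This metric is of negative type, and \eqref{eq:assign}--\eqref{eq:diam} are immediate.

Consider \eqref{eq:spread}. If $R<1/h$ then its left side is zero, so let $R\ge1/h$. Machine $i$ receives total size exactly $s_i$, divided equally among the labels. Hence the left side is at most $2^{k+1}\alpha$, where $\alpha$ is the fraction of labels at Hamming distance less than $2Rn$ from the label of $x$. It suffices to show that $\alpha\le9R$. This is clear for $R\ge1/8$. For $R<1/8$, Chebyshev's inequality gives $\alpha\le4/n\le9/h\le9R$.

\medskip\noindent\textbf{Every schedule has makespan at least $(h-1)/8$.}
Any two subsets of $\{0,1\}^n$ of measure at least $1/4$ are within Hamming distance $2h$. Indeed, suppose they are at distance $t$, and let $f$ be the distance to the first set. Then $\operatorname{Var}f\ge t^2/16$. On the other hand $f$ is $1$-Lipschitz, so $\operatorname{Var}f\le n/4$ by the Efron--Stein inequality.

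Take a schedule of makespan at most $h$. A job of bag $a$ cannot run on a class slower than $a$, where it would take time at least $\kappa/h=2h$. The faster classes together have at most $2/\kappa$ times the total speed of class $a$. So they process at most a $2h/\kappa\le1/4$ fraction of the bag.

Let $t_a$ be the first time by which a quarter of bag $a$ has finished. At time $t_{a+1}$, the labels of the finished jobs of bag $a+1$ have measure at least $1/4$. No unfinished job of bag $a$ has a label within distance $2h$ of these. So the labels of the unfinished jobs have measure less than $1/4$, and more than three quarters of bag $a$ has finished.

Hence at least half of bag $a$ finishes during $[t_a,t_{a+1}]$, and at least $hm_a/4$ of these jobs run on class $a$. Each machine of the class finishes at most $h(t_{a+1}-t_a)+1$ of them. This gives $t_{a+1}-t_a\ge1/4-1/h\ge1/8$. Summing over $a<h$ proves the bound, which is $\Omega(\sqrt{\log m})$.
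\end{proof}

\section{Missing Proofs of Section~\ref{sec:sparse}}\label{app:arv}

\begin{proof}[Proof of Corollary~\ref{cor:arv}]
Replace each point $x$ by $\lfloor2n\pi(x)\rfloor$ copies. The total number $n'$ of copies lies in $[n,2n]$. A ball of radius $R$ contains at most $n/2\le n'/2$ of them.

Since $d$ is a squared Euclidean distance, the Gaussian kernel $e^{-d(x,x')/R}$ is positive semidefinite. So there are unit vectors with these inner products. Their squared distances are $2(1-e^{-d(x,x')/R})$. These obey the triangle inequality, because $t\mapsto1-e^{-t}$ is concave, increasing, and zero at $0$.

Each copy is at distance more than $R$ from at least $n'/2$ others, and each such pair has squared distance more than $1$. So Theorem~\ref{thm:arv} applies with $c=1/4$, and yields two sets of at least $c'n'$ copies each. Let $V_1$ and $V_2$ be the underlying sets of points. Each has measure at least $c'n'/(2n)\ge c'/2$. Since $1-e^{-t}\le t$, we also have $2\,d(V_1,V_2)/R\ge c'/\sqrt{\log 2n}$.
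\end{proof}

\end{document}
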